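\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\scal}{\operatorname{scal}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Critical Exponent for Families of Isometric Immersions]{The Critical H\"older Exponent for Families of Isometric Immersions of Three-Manifolds into $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed oriented Riemannian three-manifold with nonzero total scalar curvature. We prove that differentiable families of isometric $C^{1,\theta}$-immersions $M\to\R^5$ satisfy the $h$-principle if $\theta<1/2$ and violate it if $\theta>1/2$. The failure comes from an obstruction which is present in every even codimension $k<\dim M$ as soon as $\theta>k/(k+2)$: the normal Euler number of a $k$-parameter family vanishes unless the $k$-th total Lipschitz--Killing curvature of $g$ does.
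\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a smooth, closed and connected Riemannian $n$-manifold and $g_0$ is the Euclidean metric. An immersion $u:M\to\R^{n+k}$ is \emph{isometric} if
\begin{equation}\label{iso}
u^*g_0=g,
\end{equation}
and \emph{short} if $g-u^*g_0$ is positive definite. By the theorem of Nash and Kuiper \cite{nash,kuiper}, short immersions of positive codimension are uniform limits of isometric $C^1$-immersions. Gromov \cite{gromov} recognized this as an $h$-principle which also holds for families: in class $C^1$, equation \eqref{iso} puts no topological restriction on a family of immersions.

It is a long-standing problem to find the H\"older exponent $\theta$ at which the $h$-principle for $C^{1,\theta}$-solutions breaks down. The values $1/3$ and $1/2$ have both been proposed (see \cite[Question 36]{gromov2}, \cite[Section 10]{ds} and \cite{chi}). In codimension one, Borisov \cite{borisov} proved that positively curved surfaces are rigid for $\theta>2/3$. Flexibility, after work of Borisov, of Conti, De Lellis and Sz\'ekelyhidi \cite{cds} and of Cao, Hirsch and Inauen \cite{chi}, was established by Inauen \cite{inauen} for $\theta<1/(2n-1)$. In higher codimension better exponents are available (see \cite{kallen,chil,ll,il}), and all $\theta<1$ are reached when $k$ is large. Evidence for the value $1/2$ was found by De Lellis and Inauen \cite{di} and by Cao and Inauen \cite{ci}. They showed that it is the threshold above which the Levi-Civita connection is the tangential part of the Euclidean one. That property holds in arbitrarily large codimension, so by itself it does not obstruct the $h$-principle.

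In this paper we determine the critical exponent for families of immersions of three-manifolds into $\R^5$, which is both Whitney's dimension $2n-1$ and Nash's dimension $n+2$. It equals $1/2$. Above this exponent, entire homotopy classes of families contain no isometric representative.

\subsection{Main Results}

Let $P$ be a closed manifold. A \emph{differentiable family} of $C^{1,\theta}$-maps is an element $p\mapsto u_p$ of $C^1(P;C^{1,\theta}(M,\R^{n+k}))$. A family is \emph{smooth} if it is smooth as a map on $M\times P$. Two families of immersions are \emph{homotopic} if they are homotopic as maps from $P$ to the space of $C^1$-immersions.

\begin{definition}
The \emph{$h$-principle for families} holds for isometric $C^{1,\theta}$-immersions $M\to\R^{n+k}$ if every smooth family of immersions, over any closed manifold $P$, is homotopic to a differentiable family of isometric $C^{1,\theta}$-immersions.
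\end{definition}

\begin{theorem}[Critical Exponent]\label{main}
Let $(M,g)$ be oriented and three-dimensional with $\int_M\scal_g\neq0$. The $h$-principle for families of isometric $C^{1,\theta}$-immersions $M\to\R^5$ holds for $0<\theta<\frac12$ and fails for $\frac12<\theta<1$.
\end{theorem}

This applies for instance to the round sphere $S^3$ and to all closed oriented hyperbolic three-manifolds. Each half follows from a more precise statement.

For even $k\leqslant n$ and oriented $M$, the total Lipschitz--Killing curvature is
\begin{equation}\label{LK}
L_k(M,g)=\int_M\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\,\Omega_{\pi_1\pi_2}\wedge\dots\wedge\Omega_{\pi_{k-1}\pi_k}\wedge\sigma_{\pi_{k+1}}\wedge\dots\wedge\sigma_{\pi_n},
\end{equation}
where $(\sigma_i)$ is a local oriented orthonormal coframe with curvature forms $\Omega_{ij}$. In particular $L_2$ is a nonzero multiple of $\int_M\scal_g$. If $P$ is oriented and $k$-dimensional, the normal spaces of a family $u$ of immersions into $\R^{n+k}$ form an oriented bundle $\nu$ of rank $k$ over $M\times P$. The \emph{normal Euler number} $e(u)$ is the Euler number of $\nu$ over $\{x\}\times P$. It is independent of $x$ and invariant under homotopy.

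\begin{theorem}[Obstruction]\label{obstruction}
Let $k$ be even, $2\leqslant k<n$, and let $M$ and $P$ be oriented with $\dim P=k$. If $\frac{k}{k+2}<\theta<1$, then every differentiable family $u$ of isometric $C^{1,\theta}$-immersions $M\to\R^{n+k}$ satisfies
$$e(u)\,L_k(M,g)=0.$$
\end{theorem}

\begin{theorem}[Flexibility]\label{flex}
Let $n=3$ and let $v$ be a smooth family of short immersions $M\to\R^5$ over $P$. For all $0<\theta<\frac12$, $m\geqslant1$ and $\varepsilon>0$ there is a family $u\in C^m(P;C^{1,\theta}(M,\R^5))$ of isometric immersions which is homotopic to $v$ and satisfies $|u-v|<\varepsilon$. If the $v_p$ are embeddings, the $u_p$ can be chosen to be embeddings.
\end{theorem}

Theorem \ref{obstruction} also bounds the critical exponent in higher dimensions.

\begin{coro}[Even Codimension]\label{even}
Let $k$ be even with $2\leqslant k<n$, and let $M$ be parallelizable with $L_k(M,g)\ne0$, for example $S^k\times T^{n-k}$ with the standard product metric. Then the $h$-principle for families of isometric $C^{1,\theta}$-immersions $M\to\R^{n+k}$ fails for $\theta>\frac k{k+2}$.
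\end{coro}

\begin{remark}
Theorem \ref{obstruction} uses differentiability in the parameter. We do not determine the critical exponent for single immersions or for merely continuous families, and we do not decide the case $\theta=1/2$.
\end{remark}

The closest relative of Theorem \ref{obstruction} known to us is the invariance of the total mean curvature of a hypersurface under bending \cite{ar,rs}, in particular its derivation from Stokes' theorem and the rotation field in \cite{alexandrov}. Our proof combines Chern's transgression with the commutator estimate of Constantin, E and Titi \cite{cet}, which was applied to \eqref{iso} in \cite{cds}.

The proof of Theorem \ref{flex} uses the integration by parts of \cite{chi} and K\"all\'en's absorption of errors \cite{kallen}. The idea of alternating between normal directions appears in Lewicka's work on the Monge--Amp\`ere system \cite{lewicka}. We combine these with an anisotropic rescaling after each step. To localize, we work with short maps whose defect vanishes at the boundary and cut off the corrugations where the defect is small. This follows Hungerb\"uhler and Wasem \cite{hw} and, in H\"older classes, Cao and Sz\'ekelyhidi \cite{cs1,cs2}.

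\subsection{Organization of the Paper}
Section 2 contains the proof of Theorem \ref{obstruction}. In Section 3 we carry out convex integration for a quadratic model of \eqref{iso}. In Section 4 we iterate the model construction in order to add a small, compactly supported metric to a family of immersions (Proposition \ref{local}). Section 5 deduces Theorem \ref{flex}, Corollary \ref{even} and Theorem \ref{main}.

\section{The Obstruction}

\subsection{Smoothing}
We write $\nabla^j$ for coordinate derivatives in $x\in M$ and $\partial_p^\gamma$ for coordinate derivatives in $p\in P$. Let $0<\beta<1$ and let $v$ be a family of class $C^m$ with values in $C^{1,\beta}$ whose induced metric $v^*g_0=\nabla v^T\nabla v$ is smooth in $(x,p)$. For $0<\ell\leqslant1\leqslant T$, we call $w$ an \emph{$(\ell,T)$-smoothing} of $v$ if it is smooth in $x$ and, for $|\gamma|\leqslant m$,
\begin{equation}\label{smoothing}
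\begin{aligned}
|\nabla^j\partial_p^\gamma(w-v)|&\leqslant C\ell^{1+\beta-j}T^{|\gamma|}&&(j=0,1),\\
|\nabla^j\partial_p^\gamma w|&\leqslant C_j\ell^{1+\beta-j}T^{|\gamma|}&&(j\geqslant2),\\
|\nabla^j\partial_p^\gamma(w^*g_0-v^*g_0)|&\leqslant C_j\ell^{2\beta-j}T^{|\gamma|}&&(j\geqslant0),
\end{aligned}
\end{equation}
with constants independent of $\ell$ and $T$. This notion does not depend on the chart.

\begin{lemma}[Smoothing]\label{smooth}\leavevmode
\begin{enumerate}[(i)]
\item In a chart, the convolution $v_\ell$ in $x$ with an even mollifier of width $\ell$ is an $(\ell,1)$-smoothing.
\item Let $w_i$ be $(\ell,T)$-smoothings and let $\chi_i$ be a partition of unity of bounded multiplicity with $|\partial_p^\gamma\chi_i|\leqslant CT^{|\gamma|}$ and $|\nabla^j\partial_p^\gamma\chi_i|\leqslant C_j\ell^{\beta-j}T^{|\gamma|}$ for $j\geqslant1$. Then $w=\sum\chi_iw_i$ is an $(\ell,T)$-smoothing.
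\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the first two estimates are standard. The third follows from the smoothness of $v^*g_0$, Leibniz' rule in $p$, and the commutator estimate \cite{cet,cds}
$$\|(f_1f_2)_\ell-(f_1)_\ell(f_2)_\ell\|_{C^j}\leqslant C_j\ell^{2\beta-j}\|f_1\|_{C^\beta}\|f_2\|_{C^\beta}.$$
In (ii), the differences $w_i-w_{i'}$ obey the bound $C_j\ell^{1+\beta-j}T^{|\gamma|}$ for all $j\geqslant0$. Near a given point write $w=w_1+\sum\chi_i(w_i-w_1)$, where $w_1$ is one of the maps defined there. This gives the first two estimates. It also shows that $\nabla w-\sum\chi_i\nabla w_i$ obeys the bound in the third line of \eqref{smoothing}. The third estimate now follows by putting $A_i=\nabla w_i$ in
$$\Big(\sum\chi_iA_i\Big)^T\Big(\sum\chi_iA_i\Big)=\sum\chi_iA_i^TA_i-\frac12\sum_{i,i'}\chi_i\chi_{i'}(A_i-A_{i'})^T(A_i-A_{i'}).\qedhere$$
\end{proof}

\subsection{Transgression}
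Let $E$ be an oriented Euclidean vector bundle over a closed oriented manifold $X$. We use the graded commutative algebra of forms with values in $\bigwedge E$ and identify $\mathfrak{so}(E)$ with $\bigwedge^2E$ (see \cite[Section 1.6]{bgv}). Let $[\omega]$ denote the coefficient of the volume element of $E$ in $\omega$. A metric connection $D$ with curvature $F$ satisfies $\mathrm d[\omega]=[D\omega]$ and $DF=0$.

\begin{lemma}[Transgression]\label{trans}
Let $E$ have rank $r+2j$ with $r,j\geqslant1$. Let $\sigma$ be an $E$-valued one-form, $\chi$ a closed form of degree $\dim X-r-2j$, and $D_s=D_0+sa$ a line of metric connections with curvatures $F_s$. Then
$$\frac{\mathrm d}{\mathrm ds}\int_X[\sigma^rF_s^j]\wedge\chi=-rj\int_X[\sigma^{r-1}(D_s\sigma)\,a\,F_s^{j-1}]\wedge\chi.$$
\end{lemma}

\begin{proof}
The elements $\sigma$ and $F_s$ have even total degree, and $\partial_sF_s=D_sa$. Hence
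$$j\,\mathrm d[\sigma^raF_s^{j-1}]=\partial_s[\sigma^rF_s^j]+rj[\sigma^{r-1}(D_s\sigma)aF_s^{j-1}].$$
Multiply by $\chi$ and apply Stokes' theorem.
\end{proof}

\subsection{Proof of Theorem \ref{obstruction}}
By Lemma \ref{smooth} with $\beta=\theta$, $m=1$ and a fixed partition of unity, $u$ has an $(\ell,1)$-smoothing $w$ on $X=M\times P$ for all small $\ell$. We use \eqref{smoothing} only for quantities involving at most three $x$-derivatives and one $p$-derivative of $w$. After an approximation in $C^1(P;C^3)$ we may therefore assume that $w$ is smooth on $X$. For small $\ell$ it is a family of immersions with $e(w)=e(u)$. Put
$$g_p=w_p^*g_0,\qquad\kappa=\ell^{\theta-1},\qquad\eta=\ell^{2\theta}\kappa^k=\ell^{(k+2)\theta-k}.$$
By assumption $\eta\to0$ as $\ell\to0$.

A form on $X$ has type $(i,j)$ if it has degree $i$ along $M$ and degree $j$ along $P$. Accordingly $\mathrm d=\mathrm d_M+\mathrm d_P$. We say that a form has \emph{size} $c$ if its components of type $(i,j)$ are bounded by $Cc\kappa^i$ with $C$ independent of $\ell$. Sizes multiply, and a form of top degree and size $\ell^{2\theta}\kappa^{k-n}$ has integral $O(\eta)$.

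\medskip\noindent\emph{Step 1: Two connections.}
Split the trivial bundle $X\times\R^{n+k}$ as $\mathcal T\oplus\nu$, where $\mathcal T$ is the image of $\sigma=\mathrm d_Mw$, and let $\Pi$ be the projection onto $\mathcal T$. We identify $\mathcal T$ with $(TM,g_p)$. Let $D^{\mathcal T}$ be the connection which is the Levi-Civita connection of $g_p$ along $M$ and equals $\mathrm d_P+\frac12g_p^{-1}\mathrm d_Pg_p$ along $P$. It is metric. Let $D^\nu$ be the projection of $\mathrm d$ to $\nu$. Then
$$D^{\mathcal T}\oplus D^\nu=\mathrm d+A+a,\qquad a=(2\Pi-1)\,\mathrm d_M\Pi,$$
where $A$ has type $(0,1)$. In coordinates, $A$ is linear in $\mathrm d_P\nabla w$ with coefficients that are smooth functions of $\nabla w$. Both $A$ and $a$ are skew-symmetric. Let $D_s=\mathrm d+A+sa$ for $0\leqslant s\leqslant1$.

The form $a$ has size $1$, and so has $F_s$. Indeed, the $(2,0)$-part of $F_s$ is $2s\,\mathrm d_M\Pi\wedge\mathrm d_M\Pi+s^2a\wedge a=O(\kappa^2)$. The $(1,1)$-part is linear in $\nabla^2w$ and $\partial_p\nabla^2w$ with bounded coefficients, hence $O(\kappa)$. The $(0,2)$-part $\mathrm d_PA+A\wedge A$ is quadratic in $\mathrm d_P\nabla w$ because $\mathrm d_P^2=0$, hence bounded.

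Since the Levi-Civita connection is torsion free and $\mathrm d_M\sigma=0$, the action of $a$ on $\sigma$ gives zero. Thus
$$D_s\sigma=D^{\mathcal T}\sigma=\tfrac12g_p^{-1}\mathrm d_Pg_p\wedge\sigma.$$
Here $\mathrm d_Pg_p=\mathrm d_P(g_p-g)=O(\ell^{2\theta})$. So $\sigma$ has size $\kappa^{-1}$ and $D_s\sigma$ has size $\ell^{2\theta}\kappa^{-1}$. Lemma \ref{trans} with $r=n-k$, $j=k$ and $\chi=1$ gives
\begin{equation}\label{compare}
\int_X[\sigma^{n-k}F_1^k]=\int_X[\sigma^{n-k}F_0^k]+O(\eta).
\end{equation}

\medskip\noindent\emph{Step 2: The integral for $D_0$ vanishes.}
The curvature $F_0$ is the sum of $\mathrm d_MA$ and a form of type $(0,2)$. To reach degree $n$ along $M$, all $k$ curvature factors must be $\mathrm d_MA$. Therefore
$$[\sigma^{n-k}F_0^k]=[\sigma^{n-k}(\mathrm d_MA)^k]=\mathrm d_M[\sigma^{n-k}A(\mathrm d_MA)^{k-1}],$$
and the integral is zero because $M$ is closed.

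On the other hand $F_1=F^{\mathcal T}+F^\nu$, and $\sigma$ takes values in $\mathcal T$. Only the term with $k/2$ factors $F^\nu$ contributes to the left side of \eqref{compare}. The closed form $\chi=[(F^\nu)^{k/2}]$ has size $1$ and is a fixed nonzero multiple of the Euler form of $\nu$. We obtain
\begin{equation}\label{split}
\int_X[\sigma^{n-k}(F^{\mathcal T})^{k/2}]\wedge\chi=O(\eta).
\end{equation}

\medskip\noindent\emph{Step 3: Return to the metric $g$.}
Let $D^g$ be the Levi-Civita connection of $g$ and $\sigma^g$ the identity of $TM$, both pulled back to $X$. Then $D^g\sigma^g=0$. The isometry $(g^{-1}g_p)^{1/2}:(TM,g_p)\to(TM,g)$ carries $\sigma$ to $\sigma^g$ plus a form of size $\ell^{2\theta}\kappa^{-1}$. Hence \eqref{split} remains true with $\sigma^g$ in place of $\sigma$.

The same isometry carries $D^{\mathcal T}$ to a metric connection $D^g+\Gamma$. By \eqref{smoothing}, the parts of $\Gamma$ of types $(1,0)$ and $(0,1)$ are $O(\ell^{2\theta-1})$ and $O(\ell^{2\theta})$, so $\Gamma$ has size $\ell^\theta$. The parts of $D^g\Gamma$ of types $(2,0)$ and $(1,1)$ are $O(\ell^{2\theta-2})$ and $O(\ell^{2\theta-1})$, and its $(0,2)$-part is quadratic in $\mathrm d_Pg_p$. Thus the curvature of $D^g+s\Gamma$ has size $1$, while $(D^g+s\Gamma)\sigma^g$ has size $\ell^\theta\kappa^{-1}$. Lemma \ref{trans} with $r=n-k$ and $j=k/2$ now yields
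$$\int_X[(\sigma^g)^{n-k}(F^g)^{k/2}]\wedge\chi=O(\eta).$$
The first factor is the pullback of a nonzero constant multiple of the integrand in \eqref{LK}. So the left side is a fixed nonzero multiple of $L_k(M,g)\,e(u)$. Letting $\ell\to0$ finishes the proof. \qed

\section{Convex Integration}

From now on $n=3$ and $k=2$. Fix integers $m\geqslant 1$ and $N\geqslant2$ and a weight $\tau\geqslant1$, and let $\mu$ be a large parameter. For a function $f$ on an open subset of $\R^3\times\R^{\dim P}$ we write $f=O_\lambda(c)$ if
$$|\nabla^j\partial_p^\gamma f|\leqslant C_j\,c\,\lambda^j\tau^{|\gamma|}\qquad(j\geqslant0,\ |\gamma|\leqslant m),$$
and we put $O=O_1$. The constants are independent of $\mu$ and $\tau$. All constructions in this section use only pointwise operations and differentiation in the space variables. Hence they apply on any open set. Each constant in a conclusion, and the lower bound required of $\mu$, depends only on $N$, $m$ and finitely many of the constants in the hypotheses.

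Let $B=(B^1,B^2)$ be a pair of symmetric tensors, which will play the role of the second fundamental form. For a map $\varphi$ to $\R^2$ and a one-form $w$ put
$$Q_B(\varphi,w)=\sum_{\alpha=1}^2\big(\nabla\varphi^\alpha\otimes\nabla\varphi^\alpha-2\varphi^\alpha B^\alpha\big)+2\sym\nabla w.$$
This is the leading change of the metric under a normal displacement $\varphi$ and a tangential displacement $w$. A \emph{state} is a pair $(D,B)$, where $D$ is a symmetric tensor, the defect. The \emph{move} $(\varphi,w)$ replaces it by $(D-Q_B(\varphi,w),\,B+\nabla^2\varphi)$. Expanding shows that the move $(\varphi,w)$ followed by $(\tilde\varphi,\tilde w)$ is the single move
\begin{equation}\label{compose}
\Big(\varphi+\tilde\varphi,\ w+\tilde w-\sum\nolimits_\alpha\tilde\varphi^\alpha\nabla\varphi^\alpha\Big).
\end{equation}
These notions are invariant under linear changes of coordinates.

\subsection{Corrugation}
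One normal direction suffices to remove one row of the defect to high order. The following Lemma is an anisotropic version of the corresponding argument in \cite{chi}. In it, $O^*$ is defined like $O$, except that each derivative in $z_1$ may cost a factor $\mu$. For a matrix entry with indices $a,b$, let $\#_i$ be the number of these two indices that equal $i$.

\begin{lemma}[Removing a Row]\label{row}
Let $G=I+O(\mu^{-2})$ and $A=O(\mu^{-1})$ be symmetric matrix fields in the variables $z$, and let $K=2N+2$. For large $\mu$ there are a function $\varphi$ and a one-form $w$, both $O^*(\mu^{-1})$, such that
$$G-\big(\nabla\varphi\otimes\nabla\varphi-2\varphi A+2\sym\nabla w\big)=\operatorname{diag}(0,1,1)+F+E,$$
where $F=O^*(\mu^{-2})$ has vanishing first row and column and $E=O^*(\mu^{-K})$.
\end{lemma}

\begin{proof}
Let $(j_r,\epsilon_r)$, $r=1,\dots,4$, enumerate $\{2,3\}\times\{\pm1\}$. Put
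$$\xi_r=e_1+\frac{\epsilon_r}{\mu}e_{j_r},\qquad l_r(Y)=\frac14Y_{11}+\frac{\epsilon_r\mu}2Y_{1j_r}.$$
For every symmetric $Y$, the matrices $Y$ and $\sum l_r(Y)\,\xi_r\otimes\xi_r$ have the same first row. We take
$$\varphi=\sum_{r=1}^4\frac{\sqrt2\,a_r}{r\mu}\sin(r\mu\,\xi_r\cdot z)$$
with amplitudes $a_r=O(1)$. The four frequencies in $z_1$ are distinct, and the frequencies in $z_2$ and $z_3$ are bounded. Therefore
\begin{equation}\label{expand}
\nabla\varphi\otimes\nabla\varphi-2\varphi A=\sum_ra_r^2\,\xi_r\otimes\xi_r+\mu^{-2}Y(a)+W,\qquad Y(a)=\sum_r\frac{\nabla a_r\otimes\nabla a_r}{r^2},
\end{equation}
where each entry $W_{ab}$ is a sum of terms $fe^{il\mu z_1}$ with $1\leqslant|l|\leqslant8$ and $f=O(\mu^{\#_1-2})$.

To choose the amplitudes, set $a_r^{(0)}=\frac12$ and
$$a_r^{(s+1)}=l_r\big(G-\mu^{-2}Y(a^{(s)})\big)^{1/2}.$$
By induction on $s\leqslant K$, the radicand is $\frac14+O(\mu^{-1})$ and $a^{(s+1)}-a^{(s)}=O(\mu^{-s-1})$. Take $a=a^{(K)}$. The sum of the first two terms on the right of \eqref{expand} then has the first row of $G$ up to $O(\mu^{-K})$, and its lower $2\times2$ block is $O(\mu^{-2})$.

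It remains to cancel the first row of $W$. The linear operation
$$\mathcal I(fe^{il\mu z_1})=e^{il\mu z_1}\sum_{s=0}^{K-1}\frac{(-\partial_1)^sf}{(il\mu)^{s+1}}$$
gains a factor $\mu^{-1}$, commutes with conjugation, and is a right inverse of $\partial_1$ up to the error $-e^{il\mu z_1}(-\partial_1)^Kf/(il\mu)^K$. Put
$$w_1=-\tfrac12\mathcal I(W_{11}),\qquad w_j=-\mathcal I(W_{1j}+\partial_jw_1)\quad(j=2,3).$$
Then $w_1=O^*(\mu^{-1})$ and $w_2,w_3=O^*(\mu^{-2})$. The first row of $W+2\sym\nabla w$ is $O^*(\mu^{-K})$ and its lower block is $O^*(\mu^{-2})$.
\end{proof}

\subsection{Step}
We treat the three rows cyclically and use the two normal directions in turn. While one direction is in use, the curvature created in the other becomes small relative to the decreasing scale. Put
$$\Lambda=\mu^N,\qquad H=\mu\Lambda.$$

\begin{definition}
Let $i\in\mathbb Z/3$ and $\{\alpha,\alpha'\}=\{1,2\}$. A state is \emph{prepared for $(i,\alpha)$ at height $h$} in the linear coordinates $z$ if, with components and derivatives taken in these coordinates,
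$$h^{-2}D=I+O(\mu^{-2}),\qquad h^{-1}B^\alpha=O(\mu^{-1}),\qquad h^{-1}B^{\alpha'}_{ab}=O(\mu^{-1}H^{\#_{i-1}-1}).$$
\end{definition}

\begin{lemma}[Step]\label{step}
For large $\mu$, a state prepared for $(i,\alpha)$ at height $h$ in the coordinates $z$ can be moved to a state prepared for $(i+1,\alpha')$ at height $h/H$ in the coordinates
$$z_i'=\mu z_i,\qquad z_j'=Hz_j\quad(j\neq i).$$
\end{lemma}

\begin{proof}
We may assume $i=1$. Apply Lemma \ref{row} to $G=h^{-2}D-\Lambda^{-2}e_1\otimes e_1$ and $A=h^{-1}B^\alpha$, and make the move $(h\varphi e_\alpha,h^2w)$. In the coordinates $z$ the new state satisfies
$$h^{-2}D=\operatorname{diag}(\Lambda^{-2},1,1)+F+E,\qquad h^{-1}B^\alpha_{ab}=O^*(\mu^{\#_1-1}),$$
and $B^{\alpha'}$ is unchanged. In the coordinates $z'$, bounds $O^*$ become bounds $O$. Passing to $z'$ and to the height $h/H$ multiplies the entries of $h^{-2}D$ by $\Lambda^{\#_1}$ and those of $h^{-1}B$ by $\Lambda^{\#_1}/H$.

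Since $\Lambda^2\mu^{-K}=\mu^{-2}$, the normalized defect becomes $I+O(\mu^{-2})$. The normalized entries of $B^\alpha$ become $O(\mu^{-1}H^{\#_1-1})$. Those of $B^{\alpha'}$ become $O(\mu^{-1}H^{\#_3-2}\Lambda^{\#_1})$, which is $O(\mu^{-1})$ because $\#_1+\#_3\leqslant2$.
\end{proof}

Three steps divide the defect by $\Lambda^2$ and multiply all three coordinates by $\mu^3\Lambda^2$. This ratio is the origin of the exponent $1/2$.

\begin{prop}[Model Stage]\label{model}
Let $G=I+O(\mu^{-2})$ and $B=O((\mu H)^{-1})$ in coordinates $y$, and put $\omega=\mu^{2N^2+3N}$. For large $\mu$ there is a move $(\varphi,w)$ with
$$\varphi,\ \nabla\varphi,\ w=O_\omega(1),\qquad\nabla^2\varphi=O_\omega(\mu^{-N^2}\Lambda\omega),\qquad G-Q_B(\varphi,w)=O_\omega(\mu^{-2N^2}).$$
\end{prop}

\begin{proof}
The state $(G,B)$ is prepared for $(1,1)$ at height $1$. After $3N$ steps we reach a prepared state at height $h=H^{-3N}$ in the coordinates $(\mu H^2)^Ny=\omega y$. Note that $h\omega=\mu^{-N^2}$. In the coordinates $y$, the final defect is $O_\omega(h^2\omega^2)$ and $B+\nabla^2\varphi=O_\omega(h\omega^2\Lambda)$. This gives the last two estimates.

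At each step the coordinates have the form $z_j=\omega_jy_j$ with $1\leqslant\omega_j\leqslant\omega/\mu$, and the height satisfies $h\omega_j\leqslant1$. So each single move obeys the first estimate, and by \eqref{compose} so does their composition.
\end{proof}

\section{Iteration}

Call a smooth function $\rho\geqslant0$ of $(x,p)$ \emph{tame} if it has compact support and each of its derivatives is bounded by a multiple of $\rho^{1-\epsilon}$, for every $0<\epsilon<1$. The standard bump function $\exp(-1/(1-|\cdot|^2))$ is tame. So is the product of a tame function with a smooth function that is positive on its support.

\begin{prop}[Adding a Small Metric]\label{local}
For $0<\beta_*<\frac12$, $m\geqslant1$ and $\Theta\geqslant1$ there is $\delta_0>0$ with the following property. Let $\Omega\subset\R^3$ and $V\subset\R^{\dim P}$ be bounded, open and convex, and let $0<\theta<\beta\leqslant\beta_*$. Suppose that $v\in C^m(\bar V;C^{1,\beta}(\bar\Omega,\R^5))$, that $v^*g_0$ is smooth in $(x,p)$ with $\Theta^{-1}I\leqslant v^*g_0\leqslant\Theta I$, and that $\rho\leqslant\delta_0$ is tame with support in $\Omega\times V$. Then for every $\varepsilon>0$ there is $u\in C^m(\bar V;C^{1,\theta}(\bar\Omega,\R^5))$ with $u=v$ on $\{\rho=0\}$ and
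$$u^*g_0=v^*g_0+\rho I,\qquad|u-v|\leqslant\varepsilon,\qquad|\nabla u-\nabla v|\leqslant\tfrac14\Theta^{-1/2}.$$
\end{prop}

It is important that $\delta_0$ does not depend on $\beta$, $\theta$ or the H\"older norm of $v$. The proof occupies this section. Since $\beta_*<\frac12$, we can fix $N\geqslant 2$ with
$$\frac{2N^2-3}{2\beta_*}\geqslant2N^2+5N+2.$$
The number $\mu$ will be large depending only on $N$, $m$ and $\Theta$. With $\Lambda$, $H$ and $\omega$ as in Section 3, put
$$R=\mu^{2N^2-3},\qquad\delta_0=\mu^{-4N^2}\omega^{-2},\qquad J=2N.$$
Fix $\epsilon>0$ with $m\epsilon<\frac{\beta-\theta}{2\beta}$ and define
$$\delta_q=\delta_0R^{-q},\qquad\lambda_q=\lambda_0R^{q/(2\beta)},\qquad\tau_q=\lambda_0\delta_q^{-\epsilon}.$$
The choice of $N$ means that
\begin{equation}\label{ratio}
\lambda_{q+1}\geqslant\Lambda\omega\cdot\mu H\lambda_q.
\end{equation}
The frequency $\lambda_0$ is chosen last. We write $o(1)$ for a number that tends to zero as $\lambda_0\to\infty$, uniformly in $q$, with all other data fixed. At stage $q$ the symbols $O_\lambda$ refer to $\tau=\tau_q$, and their constants depend only on $N$, $m$ and $\Theta$. Only derivatives up to an order depending on $N$ enter the argument, and all estimates are meant up to that order.

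\subsection{An Adapted Short Map}
We first make $v$ smooth in $x$ on the set $\{\rho>0\}$. Choose a nonnegative $\chi\in C_c^\infty((\frac12,2))$ with $\sum_{i\in\mathbb Z}\chi(2^it)=1$ for $t>0$. For a small $c>0$ put
$$u_0=v+\sum_{i\geqslant0}\chi(2^i\rho)(v_{\ell_i}-v),\qquad\ell_i=c\,2^{-i/(2\beta)}.$$
By tameness, each derivative of $\chi(2^i\rho)$ is bounded by a multiple of $2^{\epsilon'i}$, for every $\epsilon'>0$. The $i$-th term therefore has norm at most $C2^{\epsilon'i}\ell_i^{\beta-\theta}$ in $C^m(\bar V;C^{1,\theta})$. So the series converges in this space, and $u_0\to v$ as $c\to0$.

Near a point with $\rho>0$, Lemma \ref{smooth} shows that $u_0$ is an $(\ell,\rho^{-\epsilon})$-smoothing of $v$ with $\ell=c\rho^{1/(2\beta)}$ and constants independent of $c$. Define $G_*$ on $\{\rho>0\}$ by
$$v^*g_0+\rho I-u_0^*g_0=\rho\,G_*.$$
With constants depending on $v$ and $\rho$, but not on $c$,
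\begin{equation}\label{adapted}
|\nabla^j\partial_p^\gamma(G_*-I)|\leqslant Cc^{2\beta}\ell^{-j}\rho^{-\epsilon|\gamma|},\qquad|\nabla^{j+2}\partial_p^\gamma u_0|\leqslant C\rho^{1/2}\ell^{-j-1}\rho^{-\epsilon|\gamma|}.
\end{equation}
Fix $c$ so small that $|G_*-I|\leqslant\mu^{-2}$, $|u_0-v|\leqslant\varepsilon/2$ and $|\nabla u_0-\nabla v|\leqslant\delta_0$. The normal bundle of $v$ over the convex set $\bar\Omega\times\bar V$ is trivial. Fix a smooth pair of vector fields $\nu^0$ within distance $\delta_0$ of an orthonormal frame of it.

\subsection{Cut-off}
Choose a smooth function $S:[0,\infty)\to[0,2]$ with $S(t)=t$ for $t\leqslant1$, $1\leqslant S(t)<t$ for $t>1$ and $S(t)=2$ for $t\geqslant3$, such that $\sqrt{t-S(t)}$ is smooth. Put
$$s_q=\delta_qS(\rho/\delta_q),\qquad b_q=\sqrt{s_q-s_{q+1}},\qquad U_q=\{\rho>\delta_{q+1}/2\}.$$
Then $s_0=\rho$. If $R\geqslant16$, the function $\delta_q^{-1/2}b_q$ is a fixed smooth function of $\rho/\delta_q$, bounded by $\sqrt2$ and constant for $\rho\geqslant3\delta_q$. Moreover
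\begin{equation}\label{b}
b_q=0\ \text{ where }\rho\leqslant\delta_{q+1},\qquad b_q^2\geqslant\delta_q/8\ \text{ where }\rho\geqslant\delta_q/4.
\end{equation}

All these data vary slowly at the scale $\lambda_q^{-1}$. To be precise, let $f$ be $G_*$, $\nu^0$, $\nabla u_0$, or a fixed smooth function of $\rho/\delta_q$ that is constant for large arguments. By tameness and \eqref{adapted}, its derivatives on $U_q$ are bounded by $C\delta_q^{-j/(2\beta)-\epsilon|\gamma|}$ with $C$ independent of $q$ and $\lambda_0$. Hence
\begin{equation}\label{slow}
|\nabla^j\partial_p^\gamma f|\leqslant o(1)\lambda_q^j\tau_q^{|\gamma|}\quad\text{on }U_q\qquad(j+|\gamma|\geqslant1).
\end{equation}
The second bound in \eqref{adapted} decreases with $\rho$, and $\delta_q^{1/2}\lambda_q$ increases with $q$. So in the same way
\begin{equation}\label{slow2}
\nabla^2u_0,\ \nabla\nu^0=O_{\lambda_q}\big(o(1)\delta_q^{1/2}\lambda_q\big)\quad\text{on }U_q.
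\end{equation}
Finally, $\delta_q\lambda_q\geqslant\delta_0\lambda_0$. Thus $\rho$ varies by at most $o(1)\delta_{q+1}$ on balls of radius $\lambda_q^{-1}$ in $x$.

\subsection{Stage}
We construct maps $u_q$ which on $\{\rho>0\}$ are smooth in $x$, with all $x$-derivatives of class $C^m$ in $p$. Define $E_q$ on this set by
\begin{equation}\label{defect}
v^*g_0+\rho I-u_q^*g_0=s_qG_*+E_q.
\end{equation}
We require, for $|\gamma|\leqslant m$:
\begin{enumerate}[(a)]
\item $u_q=u_0$ and $E_q=0$ where $\rho\leqslant\delta_q$;
\item $|\nabla^j\partial_p^\gamma E_q|\leqslant\mu^{-2}\delta_q\lambda_q^j\tau_q^{|\gamma|}$ for $j\leqslant J$;
\item $|\nabla^j\partial_p^\gamma u_q|\leqslant\delta_q^{1/2}\lambda_q^{j-1}\tau_q^{|\gamma|}$ on $U_q$ for $2\leqslant j\leqslant J+1$;
\item $|\partial_p^\gamma\nabla(u_q-u_0)|\leqslant\mu\,\tau_q^{|\gamma|}\sum_{i<q}\delta_i^{1/2}$.
\end{enumerate}
For $q=0$ these conditions hold by \eqref{slow2}, since $E_0=0$.

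\begin{prop}[Stage]\label{stage}
Let $\mu$ and then $\lambda_0$ be sufficiently large, independently of $q$. If $u_q$ satisfies \textup{(a)--(d)}, there is a map $u_{q+1}=u_q+Z_q$ satisfying \textup{(a)--(d)} with $q+1$ in place of $q$, such that
\begin{equation}\label{increment}
Z_q=O_{\lambda_{q+1}}(\delta_q^{1/2}\lambda_q^{-1}),\qquad\nabla Z_q=O_{\lambda_{q+1}}(\delta_q^{1/2}).
\end{equation}
\end{prop}

\begin{proof}
We drop the index $q$ from $u_q$, $E_q$, $Z_q$, $b_q$, $\delta_q$ and $\lambda_q$, and put
$$\bar\lambda=\mu H\lambda,\qquad\eta=\mu^{-2N^2}.$$
Then $(\lambda/\bar\lambda)^J\leqslant\eta$, $\delta^{1/2}\omega\leqslant\eta$ and $\eta\delta=\mu^{-3}\delta_{q+1}$. We work on the open set $\{\rho>\frac34\delta_{q+1}\}$, whose $\lambda^{-1}$-neighborhood in $x$ lies in $U_q$.

\medskip\noindent\emph{Mollification.}
Let $\mathcal M$ denote convolution in $x$ at scale $\bar\lambda^{-1}$ with a kernel that is supported in the unit ball, has integral one and has vanishing moments of orders $1,\dots,J$. Taylor's formula gives
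$$|\nabla^j(f-\mathcal Mf)|\leqslant C\bar\lambda^{j-J}\sup|\nabla^Jf|\qquad(j\leqslant J),$$
the supremum being taken over the ball of radius $\bar\lambda^{-1}$. For $\bar u=\mathcal Mu$ we get from (c)
\begin{equation}\label{moll}
\nabla^2\bar u=O_{\bar\lambda}(\delta^{1/2}\lambda),\qquad\nabla(u-\bar u)=O_{\bar\lambda}(\eta\delta^{1/2}).
\end{equation}
The second estimate holds up to order $J$, and the first for all orders.

By (d) and \eqref{slow} we have $\nabla\bar u=O_{\bar\lambda}(1)$, and $|\nabla\bar u-\nabla v|\leqslant C\mu\delta_0^{1/2}$ is small. Projecting $\nu^0$ to the normal space of $\bar u$ and orthonormalizing therefore gives a normal frame $\nu_1,\nu_2$. Put $L=\nabla\bar u(\nabla\bar u^T\nabla\bar u)^{-1}$ and $A^\alpha=\langle\nabla^2\bar u,\nu_\alpha\rangle$. By the chain rule, \eqref{slow} and \eqref{slow2},
\begin{equation}\label{frame}
\nu_\alpha,\ L=O_{\bar\lambda}(1),\qquad\nabla\nu_\alpha,\ \nabla L,\ A^\alpha=O_{\bar\lambda}(\delta^{1/2}\lambda).
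\end{equation}

\medskip\noindent\emph{The perturbation.}
Let $\zeta\in[0,1]$ be a fixed smooth function of $\rho/\delta$ which equals $0$ for $\rho\leqslant\delta/4$ and $1$ for $\rho\geqslant\delta/2$. Define
$$G=\mathcal M\big(G_*+b^{-2}E\big),\qquad B=\frac{\zeta A}{b\bar\lambda},$$
where the quotients are set to zero for $\rho\leqslant\delta/4$. By (a), (b), \eqref{b}, \eqref{slow} and \eqref{frame},
$$G=I+O_{\bar\lambda}(\mu^{-2}),\qquad B=O_{\bar\lambda}((\mu H)^{-1}),$$
and up to order $J$
\begin{equation}\label{G}
b^2G=b^2G_*+E+O_{\bar\lambda}(\eta\delta).
\end{equation}
Where $\zeta\ne1$ we have $\bar u=\mathcal Mu_0$ by (a). Hence \eqref{slow2} gives
\begin{equation}\label{edge}
(1-\zeta)A=O_{\bar\lambda}\big(o(1)\delta^{1/2}\lambda\big).
\end{equation}
Apply Proposition \ref{model} to the matrix fields $G$ and $B$, regarded as functions of $y=\bar\lambda x$. With the resulting $(\varphi,w)$ put
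$$f=\frac b{\bar\lambda}\,\varphi(\bar\lambda x,p),\qquad W=\frac{b^2}{\bar\lambda}\,w(\bar\lambda x,p),\qquad Z=\sum_\alpha f^\alpha\nu_\alpha+LW.$$
By \eqref{b}, $Z$ vanishes to infinite order where $\rho\leqslant\delta_{q+1}$, and we extend it by zero. This gives (a) for $q+1$.

\medskip\noindent\emph{Estimates for $Z$.}
In the rest of the proof $O$ stands for $O_{\omega\bar\lambda}$. Note that $\omega\bar\lambda\leqslant\lambda_{q+1}$ by \eqref{ratio}. We have $f=O(\delta^{1/2}/\bar\lambda)$, $\nabla f=O(\delta^{1/2})$ and $W=O(\delta/\bar\lambda)$. Together with \eqref{frame} this gives
\begin{equation}\label{gradZ}
\nabla Z=\sum_\alpha\nu_\alpha\otimes\nabla f^\alpha+O(\delta\omega)=\sum_\alpha\nu_\alpha\otimes\nabla f^\alpha+O(\eta\delta^{1/2}).
\end{equation}
This proves \eqref{increment}, and (d) follows for large $\mu$. Differentiating \eqref{gradZ} and using the bound for $\nabla^2\varphi$ and \eqref{ratio}, we find
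$$\nabla^2Z=O\big(\delta^{1/2}\bar\lambda\,\mu^{-N^2}\Lambda\omega\big)=O\big(\mu^{-3/2}\delta_{q+1}^{1/2}\lambda_{q+1}\big).$$
By (c), the derivatives of $u$ of orders $2,\dots,J+1$ obey the same bounds as those of $Z$. For large $\mu$ this proves (c) for $q+1$ on $U_q$. On $U_{q+1}\setminus U_q$ it follows from (a) and \eqref{slow2}.

\medskip\noindent\emph{The new defect.}
Since $\nabla\bar u^TZ=W$, the product rule gives
$$2\sym(\nabla\bar u^T\nabla Z)=2\sym\nabla W-2\sum_\alpha f^\alpha A^\alpha-2\langle\nabla^2\bar u,LW\rangle.$$
The last term is $O(\delta^{3/2})=O(\eta\delta)$. By \eqref{gradZ} and \eqref{moll},
$$\nabla Z^T\nabla Z=\sum_\alpha\nabla f^\alpha\otimes\nabla f^\alpha+O(\eta\delta),\qquad\nabla(u-\bar u)^T\nabla Z=O(\eta\delta).$$
Hence, up to order $J$,
$$u_{q+1}^*g_0-u^*g_0=Q_A(f,W)+O(\eta\delta).$$
The difference between $Q_A(f,W)$ and $b^2Q_B(\varphi,w)$, the latter computed in the variables $y$, consists of terms containing $\nabla b$ and of $-2(1-\zeta)\sum f^\alpha A^\alpha$. By \eqref{slow} and \eqref{edge} it is $O(o(1)\delta)$, hence $O(\eta\delta)$ for large $\lambda_0$. Proposition \ref{model} and \eqref{G} now give
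$$u_{q+1}^*g_0-u^*g_0=(s_q-s_{q+1})G_*+E+O(\eta\delta).$$
Comparison with \eqref{defect} shows that $E_{q+1}=O(\mu^{-3}\delta_{q+1})$ up to order $J$. For large $\mu$ this is (b).
\end{proof}

\subsection{Passage to the Limit}
Each $Z_q$ is compactly supported in $\{\rho>0\}$. Interpolation in \eqref{increment} gives
$$\|Z_q\|_{C^m(\bar V;C^{1,\theta})}\leqslant C\delta_q^{1/2}\lambda_{q+1}^\theta\tau_q^m\leqslant C'\delta_q^{\frac{\beta-\theta}{2\beta}-m\epsilon}$$
with $C'$ independent of $q$. The exponent is positive, so $u_q$ converges in $C^m(\bar V;C^{1,\theta})$ to a family $u$.

Since $s_q\to0$ and $E_q\to0$, \eqref{defect} gives $u^*g_0=v^*g_0+\rho I$ on $\{\rho>0\}$. On $\{\rho=0\}$ all terms added to $v$ vanish together with their gradients, so $u=v$ and $\nabla u=\nabla v$ there. Finally,
$$|u-v|\leqslant\varepsilon/2+C\lambda_0^{-1},\qquad|\nabla u-\nabla v|\leqslant\delta_0+2\mu\delta_0^{1/2}.$$
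The second bound is at most $\frac14\Theta^{-1/2}$ for large $\mu$, and the first is at most $\varepsilon$ for large $\lambda_0$. This proves Proposition \ref{local}. \qed

\section{The $h$-Principle}

\subsection{Global Construction}
We prove Theorem \ref{flex}. Near a point of $M\times P$, the coordinate matrix of $g-v_p^*g_0$ stays in the interior of the cone spanned by a basis of six constant positive definite matrices. Its coefficients in this basis are smooth and positive. Each basis matrix becomes the identity after a linear change of the chart. Multiplying by a partition of unity on $M\times P$ built from standard bump functions, we obtain a finite decomposition
\begin{equation}\label{decomp}
g-v_p^*g_0=\sum_i\rho_i(x,p)\,I_i.
\end{equation}
Here $I_i$ is the Euclidean metric of a chart, and $\rho_i$ is tame and supported in a product $\Omega_i\times V_i$ of convex sets that are relatively compact in their charts.

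Choose $\Theta$ such that every metric between $v_p^*g_0$ and $g$ lies between $\Theta^{-1}I_i$ and $\Theta I_i$ on $\bar\Omega_i$, for all $i$ and $p$. Fix $\beta_*\in(\theta,\frac12)$ and let $\delta_0$ be given by Proposition \ref{local}. Dividing each term of \eqref{decomp} into equal parts, we may assume that $\rho_i\leqslant\delta_0$. Let $r$ be the resulting number of terms and choose exponents
$$\beta_*=\beta_0>\beta_1>\dots>\beta_r=\theta.$$
Apply Proposition \ref{local} to the terms one after the other, the $i$-th time with exponents $\beta_i<\beta_{i-1}$ and with a tolerance less than $\varepsilon/r$. This is possible because the induced metric remains smooth and stays between $v^*g_0$ and $g$. The result is a family $u\in C^m(P;C^{1,\theta})$ of isometric immersions with $|u-v|<\varepsilon$. By the gradient bound in Proposition \ref{local}, the linear homotopy between two consecutive families consists of immersions. So $u$ is homotopic to $v$.

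\subsection{From Immersions to Embeddings}
It suffices to consider one application of Proposition \ref{local} to a family $v$ of embeddings of $M$. Let $\Sigma\subset\Omega$ be the projection of the support of $\rho$. By uniform continuity of $\nabla v$ there is $d>0$ such that the balls of radius $d$ around points $x\in\Sigma$ lie in $\Omega$, and
$$|v_p(x)-v_p(x')|\geqslant\tfrac12\Theta^{-1/2}|x-x'|$$
for $x'$ in such a ball. As $|\nabla u-\nabla v|\leqslant\frac14\Theta^{-1/2}$, the map $u_p$ separates $x$ from every other point of the ball, whatever the tolerance $\varepsilon$. For $x'\in M$ outside the ball, $|v_p(x)-v_p(x')|$ has a positive lower bound by compactness, and we take $\varepsilon$ less than half of it. Points outside $\Sigma$ are not moved. Thus every $u_p$ is injective. This completes the proof of Theorem \ref{flex}. \qed

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{even}]
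Fix a trivialization $TM=M\times\R^n$ and let $P=S^k\subset\R^{k+1}$. For $p\in P$ consider the bundle monomorphism
$$TM\to\R^{k+1}\times\R^{n-1},\qquad(x;t_1,\dots,t_n)\mapsto(t_1p,\,t_2,\dots,t_n).$$
Its normal space is $T_pS^k$. By the Smale--Hirsch theorem \cite{hirsch,em}, in positive codimension the differential is a weak homotopy equivalence from the space of immersions to the space of bundle monomorphisms. So there is a smooth family $v$ of immersions whose differentials are homotopic to the family above. Since $k$ is even, $e(v)=\pm2$. By Theorem \ref{obstruction}, no differentiable family of isometric $C^{1,\theta}$-immersions with $\theta>k/(k+2)$ is homotopic to $v$.

The manifold $S^k\times T^{n-k}$ is parallelizable, and its $L_k$ is nonzero by \eqref{LK} and the Gauss--Bonnet formula for $S^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every smooth family of immersions becomes short after a homothety. Thus Theorem \ref{flex} gives the $h$-principle for $\theta<\frac12$. Closed oriented three-manifolds are parallelizable, and $L_2(M,g)\neq0$ by assumption. So Corollary \ref{even} with $k=2$ shows that the $h$-principle fails for $\theta>\frac12$.
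\end{proof}

\end{document}
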